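\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\UU}{\operatorname{U}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\GSO}{\operatorname{GSO}}
\newcommand{\GU}{\operatorname{GU}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\tpi}{\widetilde{\pi}}
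\newcommand{\p}{\mathfrak{p}}

\begin{document}

\title[local-global principle for generic representations]
{On the local-global principle for generic representations\\ of classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a cuspidal automorphic representation which is generic at every place need not be globally generic, even up to isomorphism. This answers a question of Shahidi in the negative. For the quasi-split classical groups we find the exact obstruction, which is a character of a finite group attached to the Arthur parameter, and we list all the groups for which it can be non-trivial. We also show that the local-global principle does hold for $\GSp(2n)$ and $\GSO(2n)$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask whether the non-vanishing of the Whittaker coefficients of a cuspidal representation can be decided place by place. Let $F$ be a number field, and let $G$ be a quasi-split group over $F$ of the form $\Sp(2n)$ with $n\geq1$, $\SO(m)$ with $m\geq3$, or $\UU(m)$ with $m\geq2$. Let $N$ be the unipotent radical of a Borel subgroup of $G$. The answer is the following.

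\begin{thm}\label{T:main1}
\begin{enumerate}[(1)]
\item (Failure of the principle.) Let $G$ be one of
\[
\Sp(2n)\ (n\geq3),\qquad \SO(2n)\ (n\geq4),\qquad \text{non-split }\SO(6),\qquad \UU(2n)\ (n\geq2).
\]
Then $G(\A)$ has a tempered, locally generic cuspidal representation $\pi$ with the following property: for every generic character $\chi$ of $N(F)\backslash N(\A)$, some $\pi_v$ is not $\chi_v$-generic. In particular, all the Whittaker coefficients vanish on the whole $\pi$-isotypic space of cusp forms.
\item (The remaining groups.) For every other $G$, each locally generic cuspidal representation of $G(\A)$ is isomorphic to a globally generic one.
\end{enumerate}
\end{thm}

Our terminology is that of Shahidi \cite[Definitions 2.7 and 2.9]{Sh}.

\begin{defn}
An irreducible cuspidal representation $\pi=\otimes_v\pi_v$ is locally generic if each $\pi_v$ has a Whittaker model with respect to some generic character of $N(F_v)$. It is globally generic if $\int_{N(F)\backslash N(\A)}f(u)\overline{\chi(u)}\,du\neq0$ for some $f$ in the space of $\pi$ and some generic character $\chi$ of $N(F)\backslash N(\A)$.
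\end{defn}

Let us explain the background. Kudla, Rallis and Soudry \cite{KRS} passed from local to global genericity on $\GSp(4)$ over totally real fields, assuming $L^S(1,\pi)\neq0$. Takeda \cite[Theorem 1.5]{Tk} obtained this over all number fields from his non-vanishing theorem for theta lifts. That non-vanishing theorem has since been greatly extended \cite{GQT,Y}, and here we pursue its application to genericity.

For a general quasi-split group, Shahidi separated the problem in two. He conjectured that $\pi$ is isomorphic to a globally generic representation provided that its local Whittaker data come from one global character \cite[Conjecture 2.10]{Sh}, and he sketched in \cite[(6.8)]{Sh} how to obtain this for classical groups from Arthur's classification and automorphic descent. He also hoped that the multiplicity formulas would make the proviso automatic \cite[Introduction]{Sh}. Theorem \ref{T:main1} shows that it is not automatic. It was known that an isomorphism class of multiplicity at least two has a non-generic realization \cite[Remark 2.13]{Sh}. Our examples are different, since no realization is generic. For $\Sp(2n)$ and $\UU(2n)$ they have multiplicity one.

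Next we describe the obstruction. For simplicity let $G=\Sp(2n)$; the other groups are treated in Section \ref{S:notation}. Let $\phi=\phi_1\boxplus\cdots\boxplus\phi_k$ be a generic Arthur parameter. Let $X(\phi)$ be the group generated by the central characters of the $\phi_i$, and $X(\phi_v)$ the group generated by the determinants of the orthogonal summands of $\phi_v$. Put
\begin{equation}\label{E:Omega}
Y(\phi)=\{\omega:F^\times\backslash\A^\times\to\{\pm1\}\ :\ \omega_v\in X(\phi_v)\text{ for all }v\},
\qquad \Omega(\phi)=Y(\phi)/X(\phi).
\end{equation}
The Whittaker data at $v$ are indexed by $F_v^\times/F_v^{\times2}$. So a locally generic $\pi$ gives an idele $a$, and we put $\iota_\pi(\omega)=\omega(a)$ for $\omega\in Y(\phi)$. For all of our groups $G$ we prove

\begin{thm}\label{T:main2}
\begin{enumerate}[(1)]
\item Let $\pi$ be a locally generic cuspidal representation of $G(\A)$. Then its Arthur parameter $\phi$ is generic, $\Omega(\phi)$ is finite, and $\iota_\pi$ is a well-defined character of $\Omega(\phi)$. The following are equivalent:
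\begin{enumerate}[(a)]
\item $\pi$ is isomorphic to a globally generic representation;
\item there is a generic character $\chi$ of $N(F)\backslash N(\A)$ such that every $\pi_v$ is $\chi_v$-generic;
\item $\iota_\pi=1$.
\end{enumerate}
\item Let $\phi$ be a generic parameter. Consider the locally generic cuspidal members of its packet up to conjugation by $F$-rational similitudes. Then $\pi\mapsto\iota_\pi$ is a bijection from this set onto the dual of $\Omega(\phi)$.
\end{enumerate}
\end{thm}

The obstruction group can be large, and it is non-trivial even for some representations in the cohomology of Siegel modular varieties.

\begin{thm}\label{T:main3}
\begin{enumerate}[(1)]
\item For every $F$ and every $n\geq2$, the group $\Sp(2n)$ has a tempered generic parameter $\phi$ with $\Omega(\phi)\cong(\Z/2\Z)^{n-2}$.
\item Let $F$ be totally real. Let $G$ be $\Sp(2n)$ with $n\geq6$, or $\UU(2n)$ with $n\geq3$ relative to a CM extension. Then in Theorem \ref{T:main1}(1) one can take $\pi_v$, for every real $v$, to be a discrete series with the infinitesimal character of the trivial representation.
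\end{enumerate}
\end{thm}

Finally we turn to similitude groups, for which there is only one Whittaker datum at each place. Here the theorem of \cite{KRS,Tk} extends to every rank, with no hypothesis on $L$-functions.

\begin{thm}\label{T:main4}
Every locally generic cuspidal representation of $\GSp(2n,\A)$, or of a quasi-split $\GSO(2n,\A)$, is isomorphic to a globally generic one.
\end{thm}

The multiplicity one theorem for generic representations of $\GSp(4)$ (\cite{JS}, \cite[Corollary 1.6]{Tk}), on the other hand, does not extend.

\begin{cor}\label{C:main}
For every $F$ and every $n\geq2$, some globally generic cuspidal representation of $\GSp(2n,\A)$ has multiplicity $2^{n-2}$.
\end{cor}

The proofs rest on the endoscopic classification \cite{A,Mo}, as completed in \cite{AGIKMS,HD}, and on automorphic descent \cite{GRS}. For $\Sp(2n)$, the group $\Omega(\phi)$ is the one in Xu's multiplicity formula for $\GSp(2n)$ \cite{X}, and Theorem \ref{T:main4} and Corollary \ref{C:main} are short deductions from his work and the theorems above. What we add is the relation between this group and Whittaker coefficients, and the construction of parameters for which it is non-trivial. The underlying mechanism is that locally conjugate parameters need not be globally conjugate. It was used by Blasius \cite{B} and Lapid \cite{La} for multiplicities on $\SL(n)$, and Chenevier and Gan \cite{CG} classified such homomorphisms into $\operatorname{Spin}(7)$. Anandavardhanan and Prasad \cite{AP} studied a similar local-global question for periods on $\SL(2)$.

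Let us stress that our examples do not contradict \cite[Conjecture 2.10]{Sh}, in which the global character is given. We do not settle that conjecture for spin groups or for exceptional groups.

The paper is arranged as follows. Section \ref{S:notation} fixes the notation and states the results we quote. Theorem \ref{T:main2} is proved in Section \ref{S:obstruction}. In Section \ref{S:examples} we construct the parameters which give Theorems \ref{T:main1}(1) and \ref{T:main3}. Section \ref{S:similitude} treats the similitude groups and completes the proof of Theorem \ref{T:main1}.

\section{Notations and Preliminaries}\label{S:notation}

We write $\A$ for the adeles of $F$. We identify Hecke characters with characters of the Weil group. A representation of the Weil group which is induced from a unitary character of a quadratic or biquadratic extension is identified with the corresponding automorphic induction. For $G=\UU(m)$, let $E$ be the quadratic field defining $G$. For $G=\SO(2n)$, let $E$ be the discriminant algebra. In both cases $\omega_E$ is the associated quadratic character, which is trivial for split $\SO(2n)$.

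\subsection{Generic characters}

Fix a Borel subgroup $TN$ of $G$ and a generic character $\chi$ of $N(F)\backslash N(\A)$.

We say that $\Sp(2n)$, $\SO(2n)$ and $\UU(2n)$ are of even type. For these groups let $\tG$ be $\GSp(2n)$, $\GSO(2n)$ and $\GU(2n)$ respectively, let $\lambda$ be the similitude character, and let $\tT$ be the maximal torus of $\tG$ containing $T$. Put $\Lambda=\lambda(\tT(F))$ and $\Lambda_v=\lambda(\tT(F_v))$. These are $F^\times$ and $F_v^\times$, except that for $\SO(2n)$ they are the groups of norms from $E$ and $E_v$. The center of $\tG$ is an induced torus, so $\tT(F_v)$ surjects onto the $F_v$-points of the adjoint torus. Hence it acts transitively on the generic characters of $N(F_v)$. For $a\in\Lambda_v$, let $\chi_v^a$ be the conjugate of $\chi_v$ by an element of $\tT(F_v)$ with similitude $a$. It is well defined up to $T(F_v)$, and every generic character is of this form. Likewise the global generic characters are the $\chi^b$ with $b\in\Lambda$, up to $T(F)$.

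For the groups $\SO(2n+1)$ and $\UU(2n+1)$, which we call of odd type, $T$ itself acts transitively, both locally and globally. In this case we put $\tT=T$ and $\Lambda=\Lambda_v=\{1\}$.

\subsection{Parameters}

By ``of type $G$'' we mean orthogonal if $G$ is $\Sp(2n)$ or $\SO(2n)$, symplectic if $G=\SO(2n+1)$, conjugate-symplectic if $G=\UU(2n)$, and conjugate-orthogonal if $G=\UU(2n+1)$. For cuspidal representations of general linear groups, these notions are defined by the pole at $s=1$ of the appropriate symmetric square, exterior square or Asai $L$-function.

A generic parameter of $G$ is a sum $\phi=\phi_1\boxplus\cdots\boxplus\phi_k$ of distinct unitary cuspidal representations of type $G$, whose total degree is that of the standard representation of the dual group. The product of the central characters is required to be $1$ for $\Sp(2n)$ and $\omega_E$ for $\SO(2n)$. We view the local component $\phi_v$ as a representation of the Weil--Deligne group. Each $\phi_{i,v}$ is of type $G$ by \cite{A,Mo}.

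Let $A(\phi)$ be the group of subsets $s$ of $\{\phi_1,\dots,\phi_k\}$ under symmetric difference. For $\Sp(2n)$ and $\SO(2n)$ we admit only the subsets of even total degree. Let $\delta(s)$ be the product of the central characters of the members of $s$, restricted to $\A^\times$. Define $A(\phi_v)$ and $\delta_v$ in the same way, using the inequivalent irreducible summands of $\phi_v$ of type $G$ and their determinants restricted to $F_v^\times$. If $G$ is unitary and $v$ splits in $E$, then $A(\phi_v)$ is trivial. Put
\[
X(\phi)=\delta(A(\phi)),\qquad X(\phi_v)=\delta_v(A(\phi_v)).
\]
These are finite groups of quadratic characters. They are trivial for $G$ of odd type. For $\UU(2n)$, a summand of degree $d$ contributes $\omega_E^d$.

For $s\in A(\phi)$, let $s_v\in A(\phi_v)$ be the set of irreducible summands of type $G$ which have odd multiplicity in $\bigoplus_{\phi_i\in s}\phi_{i,v}$. The other summands can be grouped into (conjugate) dual pairs, so that
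\begin{equation}\label{E:delta}
\delta_v(s_v)=\delta(s)_v .
\end{equation}
Therefore \eqref{E:Omega} defines $Y(\phi)\supset X(\phi)$ and $\Omega(\phi)$ for every $G$. For $\Sp(2n)$, an orthogonal summand and its complement have the same determinant, so the parity condition has no effect on $X(\phi)$ and $X(\phi_v)$. Thus the definitions agree with those in the Introduction. For $\SO(2n)$ we have $\omega_E\in X(\phi)$, and so $\omega_{E,v}\in X(\phi_v)$ for all $v$.

\subsection{Packets}

Let $\phi$ be a generic parameter. Each member $\pi_v$ of the local packet $\Pi(\phi_v)$ has a character $\langle\,\cdot\,,\pi_v\rangle$ of $A(\phi_v)$, which we normalize by $\chi_v$. For $\SO(2n)$, a member is an $\OO(2n,F_v)$-orbit of representations. This causes no ambiguity about genericity, because every generic character is fixed by an element of determinant $-1$.

\begin{thm}\label{T:local}
The packet $\Pi(\phi_v)$ consists of irreducible representations and is stable under conjugation by $\tT(F_v)$. For $a\in\Lambda_v$, it has exactly one $\chi_v^a$-generic member, and this is the unique member with
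\[
\langle s,\pi_v\rangle=\delta_v(s)(a)\qquad\text{for all } s\in A(\phi_v).
\]
\end{thm}

For tempered $\phi_v$ and $a=1$ this is in \cite{A,Mo,At,V,She}. The dependence on $a$ was formulated in \cite[Sections 9--10]{GGP} and follows from \cite[Section 3]{K}; see also \cite{AG}. A non-tempered $\phi_v$ has exponents less than $\frac12$ in absolute value. Its packet is then irreducibly induced from a tempered packet (\cite{He,SV}; compare \cite[Lemma 5.5]{GI}), and the statement follows from the heredity of Whittaker models.

\begin{thm}[\cite{A,Mo}]\label{T:global}
Every representation in the discrete spectrum of $G$ has an Arthur parameter. Those whose parameter is a given generic $\phi$ are described as follows. Choose $\pi_v\in\Pi(\phi_v)$ with $\langle\,\cdot\,,\pi_v\rangle=1$ for almost all $v$. Then $\otimes_v\pi_v$ occurs if and only if
\[
\prod_v\langle s_v,\pi_v\rangle=1\qquad\text{for all }s\in A(\phi).
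\]
If $G\neq\SO(2n)$, its multiplicity is then one. If $G=\SO(2n)$, the representations whose local components lie in the orbits $\pi_v$ have total multiplicity one or two.
\end{thm}

\begin{thm}[\cite{GRS}]\label{T:descent}
Every generic parameter is the parameter of a globally generic cuspidal representation of $G(\A)$.
\end{thm}

By conjugating with $\tT(F)$, one can prescribe the global generic character in the last theorem.

\section{The obstruction to global genericity}\label{S:obstruction}

In this section we prove Theorem \ref{T:main2}. We need two lemmas. The first is known; compare \cite[Section 4]{Sh} and \cite[Proposition 4.1]{GI}.

\begin{lemma}\label{L:generic}
The Arthur parameter of a locally generic cuspidal representation is generic. Every representation in the discrete spectrum with a generic parameter is cuspidal.
\end{lemma}

\begin{proof}
Let $\pi$ be locally generic, and let $v$ be a finite place at which $G$ is split and $\pi$ and its parameter are unramified. Suppose that the Arthur $\SL(2)$ acts non-trivially. It then provides a vector in the Lie algebra of the dual group on which the Satake parameter of $\pi_v$ acts by $q_v$. An unramified representation with such a Satake parameter is not generic for any character \cite{BM,Li}, a contradiction.

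Now let $\pi$ be discrete with generic parameter $\phi$, and suppose that it is not cuspidal. Its cuspidal support has a general linear factor $\tau$. By \cite{JaS}, both $\tau$ and its (conjugate) dual occur in $\phi$, as two separate summands. But the summands of $\phi$ are (conjugate) self-dual and pairwise distinct, a contradiction.
\end{proof}

\begin{lemma}\label{L:duality}
Let $\phi$ be a generic parameter, and put
\[
K=\{k\in\A^\times:\ \omega(k_v)=1\text{ for all }v\text{ and all }\omega\in X(\phi_v)\}.
\]
Then $\A^\times/F^\times K$ is finite, and its character group is $Y(\phi)$.
\end{lemma}

\begin{proof}
For almost all $v$ the characters in $X(\phi_v)$ are unramified. Hence $K$ is an open subgroup of $\A^\times$, and it contains $\A^{\times2}$. So $\A^\times/F^\times K$ is a discrete quotient of the compact group $\A^\times/F^\times\A^{\times2}$, and is finite. A quadratic Hecke character $\omega$ is trivial on $K$ if and only if each $\omega_v$ is trivial on the annihilator of $X(\phi_v)$. By duality for the finite group $F_v^\times/F_v^{\times2}$, this means that $\omega_v\in X(\phi_v)$.
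\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main2}]
Fix a generic parameter $\phi$, and let $\Lambda_\A$ be the group of ideles $a$ with $a_v\in\Lambda_v$ for all $v$. For $a\in\Lambda_\A$, let $\pi(a)$ be the tensor product of the $\chi_v^{a_v}$-generic members of the packets $\Pi(\phi_v)$. Almost all of these members have trivial character, because $a_v$ is a unit and $X(\phi_v)$ is unramified for almost all $v$.

By Theorem \ref{T:local}, the $\pi(a)$ are exactly the locally generic members of the global packet, and
\begin{equation}\label{E:equal}
\pi(a)=\pi(a')\quad\Longleftrightarrow\quad a'\in aK.
\end{equation}
For $s\in A(\phi)$, Theorem \ref{T:local} and \eqref{E:delta} give
\[
\prod_v\langle s_v,\pi(a)_v\rangle=\prod_v\delta(s)_v(a_v)=\delta(s)(a).
\]
So by Theorem \ref{T:global} and Lemma \ref{L:generic},
\begin{equation}\label{E:automorphic}
\pi(a)\text{ is cuspidal automorphic}\quad\Longleftrightarrow\quad\omega(a)=1\text{ for all }\omega\in X(\phi).
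\end{equation}

Every locally generic cuspidal $\pi$ is of the form $\pi(a)$ for some generic $\phi$, by Lemma \ref{L:generic}. By \eqref{E:equal}, the character $\iota_\pi(\omega)=\omega(a)$ of $Y(\phi)$ does not depend on the choice of $a$. By \eqref{E:automorphic} it is trivial on $X(\phi)$. By Lemma \ref{L:duality}, $\Omega(\phi)$ is finite.

We prove (2) first. For $G$ of odd type both sets have one element, so assume that $G$ is of even type. Conjugation by an element of $\tT(F)$ with similitude $b$ carries $\pi(a)$ to $\pi(ab)$, and so does not change $\iota$.

Conversely, suppose that $\pi(a)$ and $\pi(a')$ have the same invariant. By Lemma \ref{L:duality}, $a'=abk$ with $b\in F^\times$ and $k\in K$. We claim that $b\in\Lambda$. This needs proof only for $\SO(2n)$. There $\omega_{E,v}\in X(\phi_v)$, so each $k_v$ is a norm from $E_v$. So are $a_v$ and $a'_v$, and the claim follows from the Hasse norm theorem. Hence $\pi(a')=\pi(ab)$ is conjugate to $\pi(a)$, which proves injectivity.

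For surjectivity, let $\epsilon$ be a character of $Y(\phi)$ which is trivial on $X(\phi)$. By Lemma \ref{L:duality} there is an idele $a$ with $\omega(a)=\epsilon(\omega)$ for all $\omega\in Y(\phi)$. For $\SO(2n)$ we have $\omega_E(a)=1$, so after multiplying $a$ by an element of $F^\times$ we may assume that it is a norm. Thus $a\in\Lambda_\A$ in every case. By \eqref{E:automorphic}, $\pi(a)$ is cuspidal, and its invariant is $\epsilon$.

Now we prove the equivalences in (1). Condition (b) says that $\pi=\pi(b)$ for some $b\in\Lambda$, so it is equivalent to (c) by (2). Clearly (a) implies (b).

Finally assume (b), say $\pi=\pi(b)$. By Theorem \ref{T:descent} there is a globally $\chi^b$-generic cuspidal representation $\pi_0$ with parameter $\phi$. By Theorem \ref{T:local}, it is also the member $\pi(b)$. If $G\neq\SO(2n)$, then $\pi\cong\pi_0$, and the two spaces of cusp forms even coincide.

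If $G=\SO(2n)$, let $\theta$ be conjugation by an element of $\OO(2n,F)$ of determinant $-1$ which fixes $\chi^b$. Then $\pi_0^\theta$ is also globally generic. If $\pi_0^\theta\cong\pi_0$, every local orbit has one element, and so $\pi\cong\pi_0$. Otherwise $\pi_0$ and $\pi_0^\theta$ already account for the total multiplicity in Theorem \ref{T:global}, and $\pi$ is isomorphic to one of them.
\end{proof}

\section{On parameters with non-trivial obstruction}\label{S:examples}

By Theorem \ref{T:main2}, in order to prove Theorem \ref{T:main1}(1) it is enough to find tempered generic parameters with $Y(\phi)\neq X(\phi)$. We use the following quadratic characters.

\begin{lemma}\label{L:character}
Let $S$ be a finite set of places containing the archimedean ones, and let $L/F$ be a finite abelian extension. There are infinitely many primes $\p=(p)$ outside $S$ which split completely in $L$, and for which the character of $F(\sqrt p)$ is trivial at all places in $S$ and ramified exactly at $\p$.
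\end{lemma}

\begin{proof}
Enlarge $S$ so that it contains the places above $2$ and those ramified in $L$. Choose a modulus $\mathfrak m$ supported on $S$, so large that $L$ lies in its ray class field and that every element congruent to $1$ modulo $\mathfrak m$ is a square at each $v\in S$. The trivial ray class contains infinitely many primes, and each has a generator $p\equiv1\pmod{\mathfrak m}$.
\end{proof}

We call such a character \emph{auxiliary} for $(S,L)$.

\subsection{The symplectic and orthogonal groups}

Let $\rho$ be the two-dimensional irreducible representation of a Galois extension of $F$ whose group is dihedral of order $8$. It is orthogonal. Let $H\cong(\Z/2\Z)^2$ be the group of characters of this Galois group; it contains $\det\rho\neq1$.

Given a quadratic character $\alpha\neq1$, we can find such a $\rho$ with $\alpha\in H$ and $\alpha\neq\det\rho$. Indeed, let $L=F(\sqrt d)$ be the field of $\alpha$, and take $p$ as in Lemma \ref{L:character}, with $S$ containing the places ramified in $L$. Then $\alpha_v(p)=1$ for all $v$, so $p=x\bar x$ for some $x\in L$. The field $L(\sqrt x,\sqrt{\bar x})$ is dihedral of degree $8$ over $F$ and cyclic over $F(\sqrt{dp})$. So $\det\rho$ is the character of $F(\sqrt{dp})$.

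The following lemma is the key to the construction.

\begin{lemma}\label{L:key}
Let $S$ contain the archimedean places and the places where $\rho$ ramifies. Let $L$ be the biquadratic field cut out by $H$, and let $\omega$ be auxiliary for $(S,L)$. Let $\phi$ be a generic parameter of $\Sp(2n)$ or $\SO(2n)$ which has $\rho$ and $\rho\otimes\omega$ among its summands and satisfies $H\subset X(\phi)$. Then $\omega\in Y(\phi)$.
\end{lemma}

\begin{proof}
Let $v$ be a place with $\omega_v\neq1$, so that $v\notin S$. We show that $\omega_v\in X(\phi_v)$.

First assume that every character in $H$ is trivial at $v$. The decomposition group at $v$ then maps into the center of the dihedral group, so $\rho_v=\varepsilon\oplus\varepsilon$ with $\varepsilon^2=1$. Hence $\varepsilon$ and $\varepsilon\omega_v$ are distinct orthogonal summands of $\phi_v$. They form an element $s\in A(\phi_v)$ with $\delta_v(s)=\omega_v$.

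Next assume that $\gamma_v\neq1$ for some $\gamma\in H$. Then $v$ does not split completely in $L$, so $\omega_v$ is unramified. So is $\gamma_v$, since $v\notin S$. Therefore $\omega_v=\gamma_v$, which lies in $X(\phi_v)$ by \eqref{E:delta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main3}(1)]
Take $\rho$, $S$ and $L$ as in Lemma \ref{L:key}. Put $\omega_0=1$, and let $\omega_1,\dots,\omega_{n-2}$ be auxiliary characters ramified at distinct primes. Put
\[
\phi=(\rho\otimes\omega_0)\boxplus\cdots\boxplus(\rho\otimes\omega_{n-2})\boxplus\gamma_1\boxplus\gamma_2\boxplus\gamma_3,
\]
where the $\gamma_j$ are the three elements of $H$ other than $(\det\rho)^{n-1}$. Their product is $(\det\rho)^{n-1}$, and $\det(\rho\otimes\omega_i)=\det\rho$. The $\rho\otimes\omega_i$ are distinguished by their ramification. So $\phi$ is a tempered generic parameter of $\Sp(2n)$, and $X(\phi)=H$. By Lemma \ref{L:key}, all the $\omega_i$ lie in $Y(\phi)$.

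Let $M$ be the field cut out by $\phi$. Its Galois group is the product of the dihedral group with $(\Z/2\Z)^{n-2}$, as one sees from the inertia groups at the auxiliary primes. If $v$ splits completely in $M$, then $X(\phi_v)=1$. By the Chebotarev density theorem, every element of $Y(\phi)$ is therefore a character of this Galois group. Hence $Y(\phi)=H\times\langle\omega_1,\dots,\omega_{n-2}\rangle$.
\end{proof}

\begin{rmk}
Here is an explicit example on $\Sp(6)$ over $\Q$. Write $\eta_d$ for the character of $\Q(\sqrt d)$. The class group of $\Q(\sqrt{145})$ is cyclic of order $4$. Let $\rho$ be induced from a faithful character of it, so that $H=\langle\eta_5,\eta_{29}\rangle$. The character $\eta_{109}$ is auxiliary for $S=\{5,29,\infty\}$. Let $\pi_0$ be the globally $\chi$-generic representation with parameter
\[
\rho\boxplus(\rho\otimes\eta_{109})\boxplus\eta_5\boxplus\eta_{29}\boxplus\eta_{145}.
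\]
The prime $59$ splits in $\Q(\sqrt5,\sqrt{29})$ and is inert in $\Q(\sqrt{109})$. Replace the component of $\pi_0$ at $59$ by its conjugate under $\operatorname{diag}(59,59,59,1,1,1)$, and keep all the other components. By \eqref{E:automorphic} the result $\pi$ is cuspidal automorphic. It is locally generic, and $\iota_\pi(\eta_{109})=-1$.
\end{rmk}

\begin{prop}\label{P:orthogonal}
Let $G$ be $\SO(2n)$ with $n\geq4$, or a non-split $\SO(6)$. Then $G$ has a tempered generic parameter $\phi$ with $\Omega(\phi)\neq1$.
\end{prop}

\begin{proof}
Put $r=2n-4$. We first choose $\rho$ and distinct quadratic characters $\mu_1,\dots,\mu_r$ with product $\omega_E$, such that $\mu_1\mu_2$ and $\det\rho$ generate $H$.

If $n=3$, choose $\rho$ with $\omega_E\in H$ and $\omega_E\neq\det\rho$, and put $\mu_1=1$ and $\mu_2=\omega_E$. If $n\geq4$, take any $\rho$ and put $\mu_1=1$. Take $\mu_2\in H$ different from $1$, $\det\rho$ and $\omega_E$. Take $\mu_3,\dots,\mu_{r-1}$ independent modulo $\langle H,\omega_E\rangle$, and put $\mu_r=\omega_E\mu_2\cdots\mu_{r-1}$.

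Let $\omega$ be as in Lemma \ref{L:key}, where $S$ also contains the places at which some $\mu_j$ ramifies. Put
\[
\phi=\rho\boxplus(\rho\otimes\omega)\boxplus\mu_1\boxplus\cdots\boxplus\mu_r.
\]
Then $H\subset X(\phi)$, and so $\omega\in Y(\phi)$. The central characters of all the summands are unramified outside $S$, whereas $\omega$ is not. So $\omega\notin X(\phi)$.
\end{proof}

\begin{rmk}
The phenomenon is not limited to parameters induced from characters. Let $F'/F$ be a quadratic extension with character $\alpha$. Let $\tau$ be a cuspidal representation of $\GL(2,\A_{F'})$ whose adjoint lift $\Ad\tau$ is cuspidal and not Galois invariant. Assume that $\tau$ is a principal series above every place which does not split in $F'$. Let $\omega\notin\{1,\alpha\}$ be any quadratic character, and let $\phi_1$ be the automorphic induction of $\Ad\tau$, twisted by $\omega$. Then $\phi=\phi_1\boxplus\alpha$ is a generic parameter of $\Sp(6)$ with $X(\phi)=\{1,\alpha\}$. At a split place, $\phi_v$ has a three-dimensional orthogonal summand with determinant $\omega_v$. At any other place it contains $\omega_v$ itself. Hence $\omega\in Y(\phi)$.
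\end{rmk}

\subsection{The unitary groups and cohomological examples}

In this subsection $E/F$ is a quadratic field extension. Let $S$ consist of the archimedean places and the places ramified in $E$. Let $\beta$ and $\beta'$ be auxiliary for $(S,E)$ and ramified at different primes. Then each of the two families of characters
\[
(\beta,\ \beta\omega_E)\qquad\text{and}\qquad(\beta,\ \beta',\ \beta\beta')
\]
defines quadratic fields $F_i\neq E$ with the following property:
\begin{equation}\label{E:cover}
\text{every place of $F$ which does not split in $E$ splits in some $F_i$.}
\end{equation}
Indeed, $\beta_v=1$ for $v\in S$. If $v\notin S$ does not split in $E$, then $\beta_v$ and $\beta'_v$ are unramified, so they lie in $\{1,\omega_{E,v}\}$. Then one member of each family is trivial at $v$. We put $L_i=EF_i$.

\begin{prop}\label{P:unitary}
For $n\geq2$, the group $\UU(2n)$ has a tempered generic parameter $\phi$ with $\Omega(\phi)\neq1$.
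\end{prop}

\begin{proof}
Use the first family, and put $F_i=F_1$ for $2<i\leq n$. For $1\leq i\leq n$, let $\mu_i$ be a unitary Hecke character of $L_i$ whose restriction to $\A_{F_i}^\times$ is the quadratic character of $L_i/F_i$. Put $\phi_i=\Ind_{L_i}^{E}\mu_i$.

We can arrange that the $\phi_i$ are cuspidal and distinct. Proceeding inductively, take a finite place $v$ of $F$ which splits completely in $L_i$ and above which $\mu_i,\phi_1,\dots,\phi_{i-1}$ are unramified. Take a unitary Hecke character $\nu$ of $L_i$ which ramifies at exactly one of the four places above $v$. Replace $\mu_i$ by $\mu_i\nu/\nu^c$, where $c$ generates $\operatorname{Gal}(L_i/F_i)$. The new $\mu_i$ is not invariant under $\operatorname{Gal}(L_i/E)$, and $\phi_i$ ramifies above $v$.

By Mackey's formula, the Asai representation of $\phi_i$ contains $\Ind_{F_i}^F(\mu_i|_{\A_{F_i}^\times})$, and hence contains $\omega_E$. So $\phi_i$ is conjugate-symplectic, and $\phi=\phi_1\boxplus\cdots\boxplus\phi_n$ is a tempered generic parameter. All its summands have even degree, so $X(\phi)=1$.

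Let $v$ be a place which does not split in $E$. By \eqref{E:cover} it splits in some $F_i$, and then $\phi_{i,v}$ is a sum of two conjugate-symplectic characters of $E_v^\times$. So $\omega_{E,v}\in X(\phi_v)$. At all the other places $\omega_{E,v}=1$. Hence $\omega_E\in Y(\phi)$.
\end{proof}

Theorem \ref{T:main1}(1) now follows from Theorems \ref{T:main2} and \ref{T:main3}(1) and Propositions \ref{P:orthogonal} and \ref{P:unitary}.

\begin{proof}[Proof of Theorem \ref{T:main3}(2)]
Let $E$ be a CM extension of $F$, which in the unitary case is the one defining $G$. We use the second family. The fields $F_1,F_2,F_3$ are totally real, so each $L_i/F_i$ is a CM extension.

For any CM extension $L/L^+$, the image of $(L\otimes\R)^\times\A_{L^+}^\times$ in the idele class group of $L$ is closed. It follows that there is a unitary Hecke character of $L$ with prescribed archimedean components $(z/|z|)^m$ which is trivial on $\A_{L^+}^\times$, provided that all the exponents $m$ are even. If they are all odd, there is one which restricts to the quadratic character of $L/L^+$.

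For $\UU(2n)$, put $F_i=F_1$ for $3<i\leq n$, and repeat the proof of Proposition \ref{P:unitary}. This time choose $\mu_i$ with the exponents $2i-1$ and $1-2i$ at the two places above each archimedean place of $E$. This already makes the $\phi_i$ cuspidal and distinct.

For $\Sp(2n)$ and $i=1,2,3$, choose $\mu_i$ trivial on $\A_{F_i}^\times$, with the exponents $4i-2$ and $4i$ at the two places above each real place of $F$. Then $\sigma_i=\Ind_{L_i}^{F_i}\mu_i$ is orthogonal with determinant $\omega_E\circ N_{F_i/F}$. Hence $\phi_i=\Ind_{F_i}^F\sigma_i$ is orthogonal of degree $4$ with trivial determinant. It is cuspidal, since the four Galois conjugates of $\mu_i$ are distinct. Let $E'\neq E$ be another CM extension of $F$. For $7\leq j\leq n$, let $\tau_j$ be induced from a character of $E'$ which is trivial on $\A^\times$ and has exponent $2j$ at every archimedean place. Then
\[
\phi=\phi_1\boxplus\phi_2\boxplus\phi_3\boxplus\tau_7\boxplus\cdots\boxplus\tau_n\boxplus\omega_{E'}^{\,n}
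\]
is a tempered generic parameter with $X(\phi)\subset\{1,\omega_{E'}\}$. If $v$ does not split in $E$, it splits in some $F_i$. For a place $w$ of $F_i$ above $v$, the representation $\sigma_{i,w}$ is an orthogonal summand of $\phi_v$ with determinant $\omega_{E,v}$. So $\omega_E$ lies in $Y(\phi)$ but not in $X(\phi)$.

In both cases, for each real $v$, $\phi_v$ is the discrete parameter with the infinitesimal character of the trivial representation. Now apply Theorem \ref{T:main2}.
\end{proof}

\section{On generic representations of similitude groups}\label{S:similitude}

In this section $\tG$ is $\GSp(2n)$ or a quasi-split $\GSO(2n)$, and $Z$ is its center. Let $\theta$ be the identity in the first case, and an outer automorphism preserving $N$ in the second. We use the following result of Xu \cite[Proposition 1.7]{X}; in his notation, $X(\phi)$ is $\alpha(\mathcal S_\phi)$.

\begin{thm}\label{T:Xu}
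Let $\tpi$ and $\tpi'$ be representations in the discrete spectrum of $\tG$. Assume that $\tpi|_{G(\A)}$ has a constituent in the packet of a generic parameter $\phi$.
\begin{enumerate}[(a)]
\item Suppose that there is a character $\omega$ of $\tG(\A)/Z(\A)G(\A)$ such that, for each $v$, $\tpi'_v\otimes\omega_v$ is isomorphic to $\tpi_v$ or $\tpi_v^\theta$. Then $\tpi'$ is isomorphic to a twist of $\tpi$ or of $\tpi^\theta$ by an automorphic character.
\item For $\tG=\GSp(2n)$, the multiplicity of $\tpi$ is the index of $X(\phi)$ in the group of quadratic Hecke characters $\omega$ with $\tpi\otimes(\omega\circ\lambda)\cong\tpi$.
\end{enumerate}
\end{thm}

We also recall some local facts from \cite{GK}. An irreducible representation of $\tG(F_v)$ restricts to a finite sum of $\tT(F_v)$-conjugate representations of $G(F_v)$. Two such representations with the same central character and a common constituent differ by a character of $\tG(F_v)/Z(F_v)G(F_v)$. For a generic representation the restriction is multiplicity free, by the uniqueness of Whittaker models. Its self-twists are then exactly the characters which are trivial on the stabilizer of a constituent.

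\begin{lemma}\label{L:extension}
Let $\pi_0$ be a globally generic cuspidal representation of $G(\A)$ with parameter $\phi$. Let $\zeta$ be a unitary character of $Z(F)\backslash Z(\A)$ extending its central character. Then there is a globally generic cuspidal representation $\tpi_0$ of $\tG(\A)$ with central character $\zeta$ whose restriction contains $\pi_0$. For $\tG=\GSp(2n)$, its multiplicity is $|\Omega(\phi)|$.
\end{lemma}

\begin{proof}
Every cusp form on $G(\A)$ with the central character of $\pi_0$ is the restriction of a cusp form on $\tG(\A)$ with central character $\zeta$ (\cite[Chapter 4]{HS}, \cite[Section 5]{X}). Apply this to a form in $\pi_0$ with a non-zero Whittaker coefficient. Decompose the extension into irreducible components, restrict each of them to $G(\A)$, and project to the $\pi_0$-isotypic space. For one of the components, say $\tpi_0$, the resulting form has a non-zero Whittaker coefficient. This form lies in the space of restrictions of $\tpi_0$, which proves the first assertion.

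For $\GSp(2n)$, Theorem \ref{T:local} shows that the stabilizer of $\pi_{0,v}$ consists of the $g$ for which $\lambda(g)$ is annihilated by $X(\phi_v)$. So the self-twists of $\tpi_{0,v}$ form the group $X(\phi_v)$, and those of $\tpi_0$ form the group $Y(\phi)$. Now use Theorem \ref{T:Xu}(b).
\end{proof}

Corollary \ref{C:main} follows from this lemma and Theorems \ref{T:main3}(1) and \ref{T:descent}.

\begin{proof}[Proof of Theorem \ref{T:main4}]
Let $\tpi$ be a locally generic cuspidal representation of $\tG(\A)$. After a twist, we may assume that its central character $\zeta$ is unitary. Restrict its forms to $G(\A)$, and let $\pi$ be an irreducible constituent of the resulting space. Then $\pi$ is cuspidal and locally generic, so its parameter $\phi$ is generic by Lemma \ref{L:generic}.

Let $\pi_0$ be a globally generic cuspidal representation with parameter $\phi$. By Theorem \ref{T:local}, $\pi_{0,v}$ is $\tT(F_v)$-conjugate to $\pi_v$ or $\pi_v^\theta$ for every $v$. In particular $\pi_0$ and $\pi$ have the same central character. So Lemma \ref{L:extension} gives a globally generic $\tpi_0$ with central character $\zeta$.

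At each place, $\tpi_{0,v}$ shares the constituent $\pi_{0,v}$ with $\tpi_v$ or $\tpi_v^\theta$, and so differs from it by a character $\omega_v$ trivial on $Z(F_v)G(F_v)$. For almost all $v$ both representations are unramified and contain the same unramified representation of $G(F_v)$, so $\omega_v$ can be taken unramified. Hence Theorem \ref{T:Xu}(a) applies. It shows that $\tpi$ is isomorphic to a twist of $\tpi_0$ or $\tpi_0^\theta$ by an automorphic character. All such twists are globally generic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main1}(2)]
If $G$ is of odd type, then $\Omega(\phi)=1$ for every $\phi$, and Theorem \ref{T:main2} applies.

Suppose that $G$ is $\Sp(2)$, $\UU(2)$, any $\SO(4)$, or the split $\SO(6)$. The simply connected cover of its derived group is a product of restrictions of scalars of groups $\SL(m)$. A cusp form $f$ on $G(\A)$ with $f(1)\neq0$ pulls back to a non-zero cusp form on this cover. By the Fourier expansion of Piatetski-Shapiro and Shalika, some translate of it has a non-zero Whittaker coefficient. So every cuspidal representation of $G(\A)$ is globally generic.

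The only group left is $\Sp(4)$. Given a generic parameter $\phi$, take $\tpi_0$ as in Lemma \ref{L:extension}. The embeddings of $\tpi_0$ into the cusp forms whose image is not globally generic form a proper linear subspace of the space of all embeddings. If $|\Omega(\phi)|>1$, then $\tpi_0$ would therefore have two different globally generic realizations. This contradicts the multiplicity one theorem for generic representations of $\GSp(4)$ (\cite{JS}, \cite[Corollary 1.6]{Tk}). Hence $\Omega(\phi)=1$, and Theorem \ref{T:main2} completes the proof.
\end{proof}

\end{document}
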